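\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bN}{\bar N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\textbf{On the roughness of the KPZ equation and the superdiffusivity of the continuous directed polymer in the entire low-temperature regime for $d\geq3$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

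\begin{document}
\maketitle

\begin{abstract}
We study the mollified Kardar--Parisi--Zhang (KPZ) equation and its directed polymer at strong coupling. In every dimension, and at every temperature at which the free energy is negative, we prove that the height at time $N$ fluctuates on a scale at least $N^{c}$ and that the endpoint of the polymer is displaced by at least $N^{1/2+c}$, for some $c>0$. Thus the strong-coupling exponents never take their mean-field values: the KPZ equation has no finite upper critical dimension. For $d\geq3$, the same polymer is therefore diffusive at high temperature and superdiffusive at low temperature.

\medskip\noindent
\textsl{Keywords}: Kardar--Parisi--Zhang equation; stochastic heat equation; continuous directed polymer; superdiffusivity; upper critical dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ},
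\[
\partial_t\mathbf H=\tfrac12\Delta\mathbf H+\tfrac12|\nabla\mathbf H|^2-\infty+\beta\xi ,
\]
is the standard continuum model of a growing interface. Here $\xi$ is space-time white noise on $\R^d\times\R$. Formally, $e^{\mathbf H}$ solves the stochastic heat equation (SHE) and is the partition function of a directed polymer.

For $d\geq3$ a roughening transition is predicted. At weak coupling the interface is flat and the polymer is diffusive. At strong coupling the height at time $N$ should fluctuate on a scale $N^{\chi}$, and the polymer should wander a distance $N^{\zeta}$, with $\chi=2\zeta-1$. On a tree, $\chi=0$ at all temperatures \cite{DS}. It has long been disputed whether the mean-field values $\chi=0$, $\zeta=1/2$ also hold above some finite upper critical dimension. We show that they do not.

\subsection{The mollified versions.}
Fix a smooth, symmetric, compactly supported probability density $\phi$ on $\R^d$. Put $R=\phi*\phi$, $\phi_\varepsilon=\varepsilon^{-d}\phi(\cdot/\varepsilon)$ and $\xi_\varepsilon=\phi_\varepsilon*\xi$. The mollified SHE and the mollified KPZ height are given by
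\[
\partial_t\mathbf Z^\beta_\varepsilon=\tfrac12\Delta\mathbf Z^\beta_\varepsilon+\beta\varepsilon^{\frac{d-2}2}\mathbf Z^\beta_\varepsilon\,\xi_\varepsilon,\qquad \mathbf Z^\beta_\varepsilon(\cdot,0)=1,\qquad \mathbf H^\beta_\varepsilon=\log\mathbf Z^\beta_\varepsilon .
\]
By the Feynman--Kac formula \cite{MSZ}, $\mathbf H^\beta_\varepsilon(x,t)$ has the law of $\log Z_{t/\varepsilon^2}$, where
\[
Z_N=\mathbf E_0\big[e^{\cH(X)-\beta^2R(0)N/2}\big],\qquad \cH(X)=\beta\int_0^N\xi_1(X_\tau,\tau)\,d\tau ,
\]
and $\mathbf P_0$ is the law of Brownian motion started at $0$. The \emph{polymer measure} is the probability measure with density proportional to $e^{\cH}$ with respect to $\mathbf P_0$. We write $\la\cdot\ra$ for its expectation. By superadditivity, the free energy
\begin{equation}\label{eq:f}
\ff(\beta)=\lim_{N\to\infty}\tfrac1N\E\log Z_N=\sup_{N>0}\tfrac1N\E\log Z_N\leq0
\end{equation}
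exists. It is nonincreasing in $\beta$ and negative for large $\beta$; see \cite{RT,CTV,Lac}. The \emph{low-temperature regime} is $\{\ff<0\}=(\bar\beta_c,\infty)$. For $d\geq3$ there is also a threshold $\beta_c\in(0,\bar\beta_c]$ below which $Z_N$ converges to a positive limit \cite{MSZ}.

\subsection{Overview of the main results.}
Wang \cite{W} identified the pointwise fluctuations of $\mathbf H^\beta_\varepsilon$ around the stationary solution throughout the $L^2$-regime, which lies below $\beta_c$. They are Gaussian and of size $\varepsilon^{(d-2)/2}$. We treat the other side of the transition.

\begin{theorem}[Informal version]
In every dimension and throughout the low-temperature regime, $\chi>0$ and $\zeta>1/2$.
\end{theorem}

Both bounds come from one estimate. The free-energy cost of keeping two samples of the polymer apart for a long time grows at least as a power of that time.

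\paragraph{Organization.} Section~\ref{s:main} states the results and Section~\ref{s:heur} explains the ideas. Section~\ref{s:outline} deduces the main theorem from three propositions, which are proved in Sections~\ref{s:mix}--\ref{s:loc}. Appendix~\ref{s:app} contains routine bounds on the noise.

\section{Main results}\label{s:main}

\subsection{Roughness and superdiffusivity.}

\begin{theorem}\label{t:main}
Assume that $d\geq1$ and $\ff(\beta)<0$. There is $c=c(d,\phi,\beta)>0$ such that, for all large $N$,
\begin{align}
\inf_{x\in\R}\ \P\big(|\log Z_N-x|\geq N^{c}\big)&\geq c,\label{eq:rough}\\
\E\big\la\1\{|X_N|\geq N^{1/2+c}\}\big\ra&\geq c.\label{eq:super}
\end{align}
\end{theorem}

\begin{corollary}\label{c:trans}
Assume that $d\geq3$, and fix $x\in\R^d$ and $t>0$.
\begin{enumerate}[label=(\roman*)]
\item If $\beta<\beta_c$, then $\mathbf H^\beta_\varepsilon(x,t)$ is tight as $\varepsilon\to0$, and $X_N/\sqrt N$ is tight under $\E\la\cdot\ra$.
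\item If $\beta>\bar\beta_c$, there is $c>0$ such that $\operatorname{Var}\mathbf H^\beta_\varepsilon(x,t)\geq\varepsilon^{-c}$ for small $\varepsilon$, and $\E\la|X_N|^2\ra\geq N^{1+c}$ for large $N$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (ii) follows from Theorem~\ref{t:main}. Part (i) is standard. The martingale $Z_N$ has a positive limit \cite{MSZ}, and for all $b,y>0$,
\[
\E\la\1\{|X_N|\geq y\sqrt N\}\ra\leq\P\big(\inf_NZ_N\leq b\big)+b^{-1}\mathbf P_0(|X_1|\geq y).\qedhere
\]
\end{proof}

\begin{remark}
Our exponent $c$ is very small and may depend on $\beta$. We do not prove that $\chi$ and $\zeta$ exist as limits. We also neither prove nor use that $\beta_c=\bar\beta_c$. That equality is known on the lattice \cite{JL1,JL2}; see \cite{HXX} for related arguments in continuous space.
\end{remark}

\subsection{Related literature and additional comments.}

\subsubsection{Lower bounds on the exponents.}
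For weak disorder we refer to \cite{CCM,CNN,W} in the $L^2$-regime and to \cite{Junk} beyond it. In $1+1$ dimensions the exponents are known for solvable models, including the equation with white noise \cite{BQS}. A superdiffusive lower bound for a Brownian polymer in $1+1$ dimensions is in \cite{BTV}. For general planar models, logarithmic lower bounds on the fluctuations are in \cite{NP,Piza,Cha,BC}. Lacoin \cite{Lac} proved superdiffusivity in higher dimensions for noise with slowly decaying correlations.

For short-range noise and $d\geq3$ we know of no published proof that the fluctuations diverge or that the polymer is superdiffusive. Junk and Lacoin \cite{JL2} list as open the problem of finding a polymer with $\zeta=1/2$ at small $\beta$ and $\zeta>1/2$ at large $\beta$. Corollary~\ref{c:trans} provides one. In the physics literature a finite upper critical dimension was argued for in \cite{LK,CM} and against in \cite{MPPR}; see \cite{MMCR} for a recent account.

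\subsubsection{Origin of the tools.}
Lower bounds on fluctuations by cheap perturbations of the noise appear in \cite{Cha,BC}. Switching off a perturbation near constraints that are almost active is an idea of Richthammer \cite{Ri}, developed by Mi{\l}o\'s and Peled \cite{MP}. The shear identity of Section~\ref{s:super} is classical; see \cite{Mej}. The use of time scaling to bound the overlap is in the spirit of Comets and Cranston \cite{CC}. Exchanging two Markov paths when they come close is a standard coupling, and so is the selection of a scale by pigeonholing an entropy. The new step is to play the statistic of Section~\ref{s:stat} against the perturbation of Section~\ref{s:growth}.

\section{Heuristic arguments}\label{s:heur}

Nothing in this section is used in the proofs. Sample a path $X$ from the polymer measure, and regard the noise along $X$ as variable and the rest as frozen. The \emph{gap} $G(B)$ of a time interval $B$ is the cost of keeping two samples apart during $B$. It increases with $B$. If gaps are at least $g$, the energy of $X$ can be changed by about $g$ without changing the favourite path, so $\log Z_N$ fluctuates by at least $g$. The favourite path also resists a force $N^{-1/2+c}$ when $N^{2c}\ll g$. By shear invariance the averaged law of the path must nevertheless respond to this force, so it must be spread over a distance $N^{1/2+c}$.

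Suppose that the gaps stay close to some $g$ over many scales. Then the cheapest alternative to $X$ is a very long detour. Take a window much shorter than this detour. Add energy to $X$ in one block $I$ of the window and remove the same amount in a later block $I'$. The long detour does not notice. Hence an amount much larger than $g$ can be moved while the law of the system hardly changes. This is what happens on a tree.

Now let $u$ lie between $I$ and $I'$, and let $M_u$ be the likelihood of $X_u$ given the past. It sees the gain in $I$ but not the loss in $I'$, so the move multiplies it by a large factor. In finite dimension, however, $|\log M_u|=O(\log N)$, and there are about $\log N$ scales. At a typical scale, the local maxima of $\log M_u$ therefore differ by $O(1)$ from one block to the next. This is a contradiction, so the gaps must grow by a constant factor every few scales.

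\section{Outline of the proof}\label{s:outline}

From now on $\beta>0$ is fixed and $N$ is large. The constants $C,c$ depend only on $d,\phi,\beta$. We write $\P$ for the joint law of $\xi$ and of a sample $X$ of the polymer measure. Further samples $X',X''$, independent given $\xi$, are called \emph{replicas}. The bracket $\la\cdot\ra$ averages over replicas with $\xi$ and $X$ fixed. Appendix~\ref{s:app} defines an event $\Omega_N$, depending only on $\xi$, with
\begin{equation}\label{eq:Omega}
\P(\Omega_N^c)=O(N^{-k})\qquad\text{for every }k.
\end{equation}

\subsection{The noise along the path, and the gaps.}
Let $\bN=\lfloor N\rfloor-1$. For an integer $1\leq s\leq\bN$, \emph{step $s$} is the time interval $[s-1,s]$. Define unit vectors in $L^2(\R^d\times\R)$ by
\[
e_s(X)(y,\tau)=\sqrt{3/R(0)}\ \phi(X_\tau-y)\,\1\{s-\tfrac23\leq\tau\leq s-\tfrac13\}.
\]
Their inner products $o_s(X',X'')=(e_s(X'),e_s(X''))$ lie in $[0,1]$. Set
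\[
r_s(X')=o_s(X,X'),\qquad q_s=\la r_s\ra,\qquad C_{st}=\la r_sr_t\ra-q_sq_t .
\]
Since $\|e_s(X')+e_s(X'')\|^2=2+2o_s(X',X'')$, we have
\begin{equation}\label{eq:excl}
r_s(X')+r_s(X'')\leq\tfrac32+o_s(X',X'').
\end{equation}
Put $\sigma^2=\beta^2R(0)/3$ and
\[
\omega_s=\sigma\,\xi(e_s(X)),\qquad \eta=\Big(X,\ \xi-\sum_s\xi(e_s(X))\,e_s(X)\Big).
\]
We regard everything as a function of $(\eta,\omega)$, and write $\partial_s=\partial/\partial\omega_s$ at fixed $\eta$. Then $\cH(X')$ is affine in $\omega$, with $\partial_s\cH(X')=r_s(X')$. Hence $\partial_s\log Z_N=q_s$ and $\partial_tq_s=C_{st}$.

\begin{lemma}\label{l:ibp}
Given $\eta$, the vector $\omega$ has density proportional to $e^{-U}$, where
\[
U=\frac{|\omega|^2}{2\sigma^2}-\sum_s\omega_s+\log Z_N .
\]
Let $F$ be a function and $V$ a vector field which, for fixed $\eta$, are smooth and bounded in $\omega$, with $\nabla F$, $\nabla V$ and $\nabla^2V$ bounded. Put $\delta(V)=\sum_s(V_s\partial_sU-\partial_sV_s)$. Then
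\begin{align}
\E[V\cdot\nabla F\mid\eta]&=\E[F\,\delta(V)\mid\eta],\label{eq:ibp}\\
\E[\delta(V)^2\mid\eta]&=\E\Big[\frac{|V|^2}{\sigma^2}+\sum_{s,t}V_sV_tC_{st}+\sum_{s,t}\partial_tV_s\,\partial_sV_t\Bigm|\eta\Big].\label{eq:ibp2}
\end{align}
\end{lemma}

\begin{proof}
If $\xi$ and $X$ are sampled independently, $X$ with law $\mathbf P_0$, then the $\omega_s$ are i.i.d.\ $\mathcal N(0,\sigma^2)$ and independent of $\eta$. The density of $\P$ with respect to that law is a constant times $e^{\cH(X)}/Z_N$, and $r_s(X)=1$. This gives $U$. Integration by parts gives \eqref{eq:ibp}. To get \eqref{eq:ibp2}, integrate by parts twice and use $\partial_t\delta(V)=\delta(\partial_tV)+(\nabla^2U\,V)_t$.
\end{proof}

Taking for $V$ a coordinate vector, we obtain
\begin{equation}\label{eq:omega}
\E\,\omega_s=\sigma^2(1-\E q_s),\qquad \E\,\omega_s^2\leq C.
\end{equation}

Fix $\lambda=N^{-4/5}$. For an interval of steps $B$, define
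\[
O_B=\sum_{s\in B}o_s(X',X''),\qquad \kappa(B)=\la e^{-\lambda O_B}\ra,\qquad G(B)=-\log\kappa(B),\qquad Y(B)=1+G(B).
\]
The \emph{gap} $G(B)$ depends only on $\xi$ and increases with $B$. It satisfies $0\leq G(B)\leq\lambda|B|$ and $|\partial_sG(B)|\leq2$. We put $Y(B)=\infty$ if $B\not\subset\{1,\dots,\bN\}$. Let
\[
B_k^+(s)=\{s+1,\dots,s+16^k\},\qquad B_k^-(s)=\{s-16^k,\dots,s-1\},
\]
and define the \emph{regularized gap}
\[
\Gamma_n(s)=\min_{0\leq k\leq n}\ \min_\pm\ 2^{n-k}\,Y(B_k^\pm(s)).
\]
Monotonicity of $G$ gives $1\leq\Gamma_n(s)\leq\Gamma_{n+1}(s)\leq2\Gamma_n(s)$. Also $\Gamma_n(s)\leq2^{n+1}$.

Fix a smooth nondecreasing $\psi$ with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty]$. For $\gamma>0$ and $n\geq0$, define the cutoffs
\[
w_s=w_s^{\gamma,n}=\prod_{k=0}^n\prod_\pm\psi\big(Y(B_k^\pm(s))/\gamma_k\big),\qquad\gamma_k=2^{k-n}\gamma .
\]
If $\Gamma_n(s)\leq\gamma$, then $w_s=0$ and $\nabla w_s=0$. If $\Gamma_n(s)\geq2\gamma$, then $w_s=1$ and $\nabla w_s=0$. Only factors with $\gamma_k>1/2$ are nonconstant, so $|\partial_tw_s|\leq C$ always.

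Let $n_*$ be the largest integer with $16^{n_*}\leq N^{0.85}$. The theorem follows from three propositions.

\begin{proposition}\label{p:cut}
Let $W$ be an interval of at most $16^n$ steps, and let $\cS=\{s\in W:\Gamma_n(s)>\gamma\}$. On $\Omega_N$, for every $s\in\cS$,
\[
\sum_{t\in W}|C_{st}|\leq C16^n\gamma^{-4},\qquad\sum_{t\in\cS}(\partial_tw_s)^2\leq C16^n\gamma^{-2}\,\1\{\Gamma_n(s)<2\gamma\}.
\]
\end{proposition}

\begin{proposition}\label{p:growth}
For every $\delta_0>0$ there is $\alpha\in(0,0.01)$ such that, for large $N$,
\[
\frac1{\bN}\sum_s\P\big(q_s\geq\tfrac{15}{16},\ \Gamma_{n_*}(s)<N^{\alpha}\big)\leq\delta_0 .
\]
\end{proposition}

\begin{proposition}\label{p:loc}
If $\ff(\beta)<0$, there is $c_0>0$ such that $\bN^{-1}\sum_s\P(q_s\geq\frac{15}{16})\geq c_0$ for large $N$.
\end{proposition}

For the rest of this section assume $\ff(\beta)<0$, and take $\delta_0=c_0/2$. Then
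\begin{equation}\label{eq:key}
\frac1{\bN}\sum_s\P\big(q_s\geq\tfrac{15}{16},\ \Gamma_{n_*}(s)\geq N^{\alpha}\big)\geq\frac{c_0}2 .
\end{equation}

\subsection{Fluctuations of the height.}
We prove \eqref{eq:rough}. Let $n$ be the least integer with $16^n\geq\bN$, let $\gamma=N^\alpha/2$, and let $V_s=\gamma w_s^{\gamma,n}/\bN$. Apply Proposition~\ref{p:cut} with $W=\{1,\dots,\bN\}$. In the last sum of \eqref{eq:ibp2} only $s,t\in\cS$ contribute, so that sum is at most $\sum_{s,t\in\cS}(\partial_tV_s)^2$. Using \eqref{eq:Omega} on $\Omega_N^c$, we get
\[
\E\,\delta(V)^2\leq\frac{\gamma^2}{\sigma^2\bN}+C\gamma^{-2}+C\leq C .
\]
Moreover $V\cdot\nabla\log Z_N=\gamma\Theta$, where $\Theta=\bN^{-1}\sum_sw_sq_s\in[0,1]$. Since $\Gamma_n\geq\Gamma_{n_*}$, \eqref{eq:key} gives $\E\Theta\geq c_0/3$. For $b>0$ and $x\in\R$, apply \eqref{eq:ibp} to $F=\arctan((\log Z_N-x)/(b\gamma))$. This yields
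\[
\E\big[\Theta\,;\,|\log Z_N-x|\leq b\gamma\big]\leq Cb .
\]
For small $b$ the right-hand side is at most $c_0/6$. Hence $\P(|\log Z_N-x|>b\gamma)\geq c_0/6$ for all $x$, which proves \eqref{eq:rough}.

\subsection{Displacement of the endpoint.}\label{s:super}
We prove \eqref{eq:super}.

\paragraph{Step 1: Shear invariance.}
For a deterministic path $y$, the noise $\xi(\cdot+y_\tau,\tau)$ has the same law as $\xi$. Take $y_0=0$ and $\dot y=v\1_{[a,b]}$, where $v\in\R^d$. The Cameron--Martin formula gives two facts.
\begin{itemize}
\item The polymer measure tilted by $e^{v\cdot(X_b-X_a)}$, averaged over $\xi$, is the law of $X+y$ under $\P$.
\item $\E\log\la e^{v\cdot(X'_b-X'_a)}\ra=|v|^2(b-a)/2$.
\end{itemize}
Write $\Delta_\tau=X'_\tau-X''_\tau$. By the second fact and Jensen's inequality,
\begin{equation}\label{eq:shear}
\log\la e^{v\cdot(\Delta_b-\Delta_a)}\ra\geq0,\qquad\E\log\la e^{v\cdot(\Delta_b-\Delta_a)}\ra=|v|^2(b-a).
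\end{equation}

\paragraph{Step 2: Localization at one time.}
Put $L=16^{n_*}$. By \eqref{eq:key} there is a deterministic integer $t\in[c_0N/8,\bN-L]$ such that, with probability at least $c_0/4$,
\begin{equation}\label{eq:biggap}
\kappa(B)\leq e^{1-N^\alpha},\qquad B=\{t+1,\dots,t+L\}.
\end{equation}
Call a real $\tau\in[t,t+L]$ \emph{bad} if
\[
\log\la e^{\pm N^{-0.45}(\Delta^i_\tau-\Delta^i_t)}\ra>N^{0.01}
\]
for some coordinate $i$ and some sign. By \eqref{eq:shear}, each $\tau$ is bad with probability at most $CN^{-0.06}$. So, with probability $1-o(1)$, the bad times have measure at most $N^{0.795}$. For $\tau$ not bad,
\[
\la\1\{|\Delta_\tau-\Delta_t|>N^{0.47}\}\ra\leq2d\exp\big(-N^{0.02}/\sqrt d+N^{0.01}\big).
\]
Let $R$ be supported in the ball of radius $\rho_0$. If $O_B>1/\lambda$, then $|\Delta_\tau|\leq\rho_0$ on a subset of $[t,t+L]$ of measure at least $N^{0.8}/3$. This subset contains non-bad times of total measure at least $1$. If also $|\Delta_t|>2N^{0.47}$, then $|\Delta_\tau-\Delta_t|>N^{0.47}$ at all these times. Finally, $\la\1\{O_B\leq1/\lambda\}\ra\leq e\kappa(B)$. Integrating the previous display over non-bad $\tau$ and using \eqref{eq:biggap}, we obtain
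\begin{equation}\label{eq:near}
\la\1\{|\Delta_t|>2N^{0.47}\}\ra\leq Ce^{-N^\alpha}
\end{equation}
with probability at least $c_0/4-o(1)$.

\paragraph{Step 3.}
Fix $v$ with $|v|=N^{-1/2+\alpha/4}$. Let $\mu$ be the polymer measure and $\mu^v$ its tilt by $e^{v\cdot X_t}$. The density of $\mu^v$ at $X''$ is the reciprocal of the average of $e^{v\cdot\Delta_t}$ over $X'$. Since $1-1/x\leq x-1$,
\[
\|\mu-\mu^v\|_{\mathrm{TV}}\leq\la|e^{v\cdot\Delta_t}-1|\ra .
\]
By \eqref{eq:shear}, $\log\la e^{2v\cdot\Delta_t}\ra\leq N^{3\alpha/4}$ with probability $1-o(1)$. Suppose that this bound and \eqref{eq:near} both hold. The event $\{|\Delta_t|\leq2N^{0.47}\}$ contributes $o(1)$ to the right-hand side above, and by Cauchy--Schwarz so does its complement. Hence $\|\mu-\mu^v\|_{\mathrm{TV}}\leq1/2$ with probability at least $c_0/5$.

Let $\ell=|v|t/2$. The events $\{|X_N|<\ell\}$ and $\{|X_N-vt|<\ell\}$ are disjoint. So, with probability at least $c_0/5$,
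\[
\mu(|X_N|\geq\ell)+\mu^v(|X_N-vt|\geq\ell)\geq\tfrac12 .
\]
By Step 1 the two terms have the same expectation. Therefore $\P(|X_N|\geq\ell)\geq c_0/20$. Since $\ell\geq cN^{1/2+\alpha/4}$, this proves \eqref{eq:super}.

\section{Mixing estimates}\label{s:mix}

In this section we show that a large gap forces the polymer measure to mix, and we prove Proposition~\ref{p:cut}.

\paragraph{Step 1: Exchanging two replicas.}

\begin{lemma}\label{l:swap}
Let $B$ be an interval of steps, and let $\xi,\xi'\in\Omega_N$ coincide up to the end of $B$. Let $X'$ and $X''$ be independent samples of the polymer measures in $\xi'$ and $\xi$. There is a random $\tau\in B\cup\{\min B-1\}$, included in the average $\la\cdot\ra$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $t\in B$. On $\{\tau=t\}$, the joint law of the restrictions of $X',X''$ to $[0,t-1]$ and to $[t,N]$ is invariant under exchanging the two restrictions to $[0,t-1]$.
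\item $\big\la\sum_{s\in B,\,s>\tau}o_s(X',X'')\big\ra\leq3/\lambda$.
\item If $\xi'=\xi$, then $\la\1\{\tau\notin B\}\ra\leq C\kappa(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_s(x,y)$ be the point-to-point partition function of step $s$; see \eqref{eq:K}. Condition on the \emph{skeleton}, that is, on the positions of both paths at integer times. Suppose that in step $s$ they go from $x',x''$ to $y',y''$. Mark the steps $s\in B$ independently, with probabilities
\[
\nu_s=\min\Big\{1,\frac{K_s(x',y'')K_s(x'',y')}{K_s(x',y')K_s(x'',y'')}\Big\}.
\]
Let $\tau$ be the last marked step, or $\min B-1$ if there is none. On $\{\tau=t\}$, step $t$ carries the weight $\nu_tK_t(x',y')K_t(x'',y'')$, which is symmetric in $x',x''$. The weights of the two pasts are the same. This proves (i).

Let $\bar o_s$ be the conditional mean of $o_s(X',X'')$ given the skeleton. We claim that, if the skeleton lies in the ball of radius $N^2$,
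\begin{equation}\label{eq:encounter}
\lambda\bar o_s\leq\nu_s+1/N .
\end{equation}
Put $A=N^{0.001}$, $a=x'-x''$ and $b=y'-y''$. For the heat kernel, the ratio defining $\nu_s$ equals $e^{-a\cdot b}$. Hence \eqref{eq:harnack} gives $\nu_s\geq A^{-4}e^{-(a\cdot b)_+}$.

Next consider two independent Brownian bridges with these endpoints. At time $\theta\in[\frac13,\frac23]$ their difference is Gaussian, with variance $2\theta(1-\theta)$ and mean $z=(1-\theta)a+\theta b$. Since $|z|^2\geq4\theta(1-\theta)\,a\cdot b$, its density on the support of $R$ is at most $Ce^{-(a\cdot b)_+/2}$. By Cauchy--Schwarz and \eqref{eq:harnack},
\[
\bar o_s\leq CA^3e^{-(a\cdot b)_+/4}\leq CA^4\nu_s^{1/4}.
\]
Young's inequality gives $\lambda\bar o_s\leq\nu_s+(C\lambda A^4)^{4/3}$, and \eqref{eq:encounter} follows.

On $\Omega_N$, the skeleton leaves the ball with probability at most $2e^{-N^2}$. For the other skeletons, \eqref{eq:encounter} gives
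\[
\lambda\sum_{s\in B}\bar o_s\prod_{t\in B,\,t\geq s}(1-\nu_t)\leq\sum_{s\in B}\nu_s\prod_{t\in B,\,t>s}(1-\nu_t)+1\leq2 ,
\]
which proves (ii). For the same skeletons,
\[
\prod_{s\in B}(1-\nu_s)\leq e^2\prod_{s\in B}(1-\lambda\bar o_s)\leq e^2\,\la e^{-\lambda O_B}\mid\text{skeleton}\ra ,
\]
because the steps are conditionally independent. As $\kappa(B)\geq e^{-N}$, (iii) follows.
\end{proof}

\begin{lemma}\label{l:mix}
Let $F$ and $F'$ be functions of a path with values in the unit ball of a Hilbert space. Let $a<b$ be integers in $[0,\bN]$. Suppose that $F$ depends only on times up to $a$, and $F'$ only on times from $b$ on. Then, on $\Omega_N$,
\[
\big|\la(F,F')\ra-(\la F\ra,\la F'\ra)\big|\leq C\kappa(\{a+1,\dots,b\}).
\]
\end{lemma}

\begin{proof}
The difference equals $\la(F(X')-F(X''),F'(X'))\ra$. Apply Lemma~\ref{l:swap} with $B=\{a+1,\dots,b\}$. By (i), the event $\{\tau\in B\}$ contributes zero. Now use (iii).
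\end{proof}

\paragraph{Step 2: Changing the future.}
The next lemma says that, on well-localized steps, no change of the future noise can appreciably increase the overlap with $X$.

\begin{lemma}\label{l:comp}
Let $I$ be an interval of $T$ steps, and let $\xi,\xi'\in\Omega_N$ coincide up to the end of $I$. Define $q'_s$ as $q_s$, with the same path $X$ but with the replica sampled in $\xi'$. Let $y_s\in[0,1]$, $s\in I$, vanish whenever $q_s<3/4$. Suppose that $\sum_{s,t}y_sy_t|C_{st}|\leq T^2\cV$ with $\cV\leq256$. Then
\[
\sum_{s\in I}y_s(q'_s-q_s)\leq C\lambda^{-1}+CT\cV^{1/3}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:swap} with $B=I$. By (i), $\la(r_s(X')-r_s(X''))\1\{\tau>s\}\ra=0$. By \eqref{eq:excl}, if $y_s>0$ then
\[
r_s(X')-r_s(X'')\leq o_s(X',X'')+2\big(q_s-r_s(X'')\big).
\]
Using (ii), we conclude that
\[
\sum_sy_s(q'_s-q_s)\leq1+\frac3\lambda+2\Big\la\max_t\Big|\sum_{s>t}y_s\big(r_s(X'')-q_s\big)\Big|\Big\ra .
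\]
Split $I$ into $k$ pieces of length at most $T/k+1$. The maximum is at most $T/k+1$ plus the sum of the absolute values of the $k$ sums over pieces. By Cauchy--Schwarz, the latter has mean at most $T\sqrt{k\cV}$. Choose $k=\lceil\cV^{-1/3}\rceil$, or let $k\to\infty$ if $\cV=0$.
\end{proof}

\paragraph{Step 3.}
\begin{proof}[Proof of Proposition~\ref{p:cut}]
If $s\in\cS$, then $\kappa(B_k^\pm(s))\leq e^{1-\gamma_k}$ for each of these intervals with $k\leq n$ that lies in $\{1,\dots,\bN\}$. Let $t\in W$ with $16^j<|t-s|\leq16^{j+1}$, so that $j<n$. One of the intervals $B_j^\pm(s)$ lies between $s$ and $t$. Lemma~\ref{l:mix} gives $|C_{st}|\leq Ce^{-\gamma_j}$. Since $16^j=16^n\gamma^{-4}\gamma_j^4$ and $\gamma<2^{n+1}$,
\[
\sum_{t\in W}|C_{st}|\leq3+C16^n\gamma^{-4}\sum_j\gamma_j^4e^{-\gamma_j}\leq C16^n\gamma^{-4}.
\]

For the second bound, suppose also that $t\in\cS$. We claim that $|\partial_tw_s|\leq C/\gamma_j$. The factors of $w_s$ with $k\geq j-2$ contribute at most $\sum_{k\geq j-2}C/\gamma_k\leq C/\gamma_j$.

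Consider a factor with $k\leq j-3$ and interval $B=B_k^\pm(s)$. Its derivative vanishes unless $\gamma_k<Y(B)<2\gamma_k$, in which case $\gamma_k>1/2$ and $\kappa(B)\geq e^{-2\gamma_k}$. Let $F(X')$ be the average of $e^{-\lambda O_B}$ over $X''$. Then
\[
\partial_tG(B)=-2\big(\la Fr_t\ra-\la F\ra q_t\big)/\kappa(B).
\]
One of the intervals $B_{j-1}^\pm(t)$ lies between $B$ and $t$. By Lemma~\ref{l:mix},
\[
|\partial_tG(B)|\leq Ce^{-\gamma_{j-1}+2\gamma_k}\leq Ce^{-\gamma_j/4}.
\]
The sum of $1/\gamma_k$ over all $k$ with $\gamma_k>1/2$ is bounded, so the claim follows.

For $|t-s|\leq1$ we have directly $|\partial_tw_s|\leq C/\gamma_0$. Hence
\[
\sum_{t\in\cS}(\partial_tw_s)^2\leq C\sum_{j\leq n}16^j\gamma_j^{-2}\leq C16^n\gamma^{-2}.
\]
The sum vanishes if $\Gamma_n(s)\geq2\gamma$.
\end{proof}

\section{A tight statistic and decay of correlations}\label{s:stat}

Let $N_*$ be the largest multiple of $16^{n_*}$ not exceeding $\bN$, so that $N_*/\bN\to1$. For $n\leq n_*$, partition $\{1,\dots,N_*\}$ into consecutive intervals of length $16^n$, called \emph{level-$n$ intervals}. A level-$n$ interval $W$ with $n\geq1$ consists of $16$ blocks of length $T=16^{n-1}$. We denote the first, second, fourth and fifth blocks by $J'$, $I$, $J$ and $I'$, and we put
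\[
h_s=T^{-1}\big(\1\{s\in I\}-\1\{s\in I'\}\big).
\]
Below, $n$ and $W$ are chosen at random, independently of everything else. The expectation $\E$ includes this choice.

\begin{lemma}\label{l:haar}
Let $\Lambda$ be a union of level-$(n_0+K)$ intervals. Choose $n$ uniformly in $\{n_0+1,\dots,n_0+K\}$, and $W$ uniformly among the level-$n$ intervals in $\Lambda$. Let $|b_s|\leq2$, where $b$ does not depend on $(n,W)$. Then the average of $b$ over $I$ minus its average over $W$ has mean square at most $C/K$. The same holds for $\sum_sh_sb_s$.
\end{lemma}

\begin{proof}
The averages of $b$ over level-$n$ intervals form a bounded reverse martingale in $n$. Its increments are orthogonal.
\end{proof}

\paragraph{Step 1: The statistic.}
For a step $u$, let $\rho_u$ be the density of $X_u$ given $\xi$, and let $\cF_u=\sigma(\eta,\omega_1,\dots,\omega_u)$. For $s\leq u$, define
\[
m_s=\la e_s(X')\ra,\qquad m_s^u=\la e_s(X')\mid X'_u=X_u\ra,\qquad q_s^u=(e_s(X),m_s^u).
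\]
Then $q_s^u$ is $\cF_u$-measurable, and $\partial_s\log\rho_u(X_u)=q_s^u-q_s$.

By the Markov property at time $u$, the conditional density of $\omega$ is the product of three factors: $\rho_u(X_u)$, a function of $\omega_{\leq u}$, and a probability density $\pi_u(\omega_{>u})$. Set
\[
M_u=\int\rho_u(X_u)\,\pi_u(\omega_{>u})\,d\omega_{>u}.
\]
For every $F\geq0$ we then have
\begin{equation}\label{eq:Mu}
M_u\,\E[F\mid\cF_u]=\int F\,\rho_u(X_u)\,\pi_u(\omega_{>u})\,d\omega_{>u}.
\end{equation}
In particular $1/M_u=\E[1/\rho_u(X_u)\mid\cF_u]$. Our statistic is
\[
D=\log\sum_{u\in J}M_u-\log\sum_{u\in J'}M_u .
\]
The next lemma is where the polynomial volume growth of $\R^d$ is essential.

\begin{lemma}\label{l:tight}
Choose $n$ uniformly in a subset of $\{1,\dots,n_*\}$ with at least $c\log N$ elements, and $W$ uniformly among the level-$n$ intervals. Then $\E|D|\leq C$.
\end{lemma}

\begin{proof}
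Let $k(y)$ be the probability density proportional to $(1+|y|)^{-d-1}$. Then
\[
\E[k(X_u)/M_u]=\E[k(X_u)/\rho_u(X_u)]=1 .
\]
Jensen's inequality and \eqref{eq:entropy} give $\E\log(1/M_u)\leq\E\log(1/k(X_u))\leq C\log N$. In the other direction, $M_u\leq\E[\rho_u(X_u)\mid\cF_u]$, so $\E M_u\leq CN$ by \eqref{eq:density}.

Put $\Phi(B)=-\log\big(|B|^{-1}\sum_{u\in B}M_u\big)$. Let $\mathcal J(W)$ be the average of $\Phi$ over the blocks of $W$, minus $\Phi(W)$. By concavity of the logarithm, $\mathcal J(W)\geq0$. Average $\mathcal J$ over the level-$n$ intervals and sum over $1\leq n\leq n_*$. The sum telescopes to the average of $\Phi$ at level $0$ minus its average at level $n_*$. By the bounds above, its expectation is at most $C\log N$. Hence $\E\mathcal J(W)\leq C$ for our random $W$.

Finally, $\Phi(W)$ is at most $\log16$ plus the minimum of $\Phi$ over the blocks. So $\Phi$ varies over the blocks by at most $16(\mathcal J(W)+\log16)$. Since $D=\Phi(J')-\Phi(J)$, the lemma follows.
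\end{proof}

\paragraph{Step 2: Decay of correlations.}
Given $\xi$, the process $u\mapsto m_s^u$ is a reverse martingale with mean $m_s$. Define
\[
\fa(s,u)=\E\big[\|m_s^u-m_s\|^2\bigm|\xi\big]=\E[q_s^u-q_s\mid\xi]\in[0,1].
\]
This is nonincreasing in $u$. We record three consequences:
\begin{gather}
\E\Big[\max_{u'\geq u}|q_s^{u'}-q_s|\Bigm|\xi\Big]\leq2\,\fa(s,u)^{1/2},\qquad|C_{st}|\leq\fa(s,t-1)^{1/2}\quad(t>s),\label{eq:a1}\\
\fa(s,u)\leq C\kappa(\{s+1,\dots,u\})\quad\text{on }\Omega_N .\label{eq:a2}
\end{gather}
The first is Doob's inequality. The second follows by conditioning the replica on its position at time $t-1$. The third is Lemma~\ref{l:mix} with $F=e_s$ and $F'=m_s^u$. Write $\fa_s=\fa\big(s,\min\{s+\lceil\sqrt N\rceil,\bN\}\big)$.

\begin{proposition}\label{p:rs}
As $N\to\infty$, $N_*^{-1}\sum_{s\leq N_*}\E\,\fa_s\to0$.
\end{proposition}

\begin{proof}
Choose $n$ uniformly among the levels with $N^{1/4}\leq16^n\leq N^{1/2}$. Their number $K$ is at least $c\log N$. Choose $W$ uniformly at level $n$, and consider the constant vector field $h$. By \eqref{eq:ibp2}, and by Lemma~\ref{l:haar} with $b_s=r_s(X')$,
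\[
\E\,\delta(h)^2\leq\E\frac2{\sigma^2T}+\E\Big\la\Big(\sum_sh_sr_s\Big)^2\Big\ra\leq\frac CK .
\]
The variable $M_u$ does not depend on $\omega_s$ for $s>u$. So, by \eqref{eq:Mu}, $h\cdot\nabla D$ is a convex combination over $u\in J$ of
\[
P_u=\frac1T\sum_{s\in I}\big(q_s^u-\E[q_s\mid\cF_u]\big)\in[-1,1].
\]
Apply \eqref{eq:ibp} to $F=A\arctan(D/A)$. Since $1-(1+x^2)^{-1}\leq|x|$, Lemma~\ref{l:tight} gives
\[
\E[h\cdot\nabla D]\leq C/A+CAK^{-1/2}.
\]
We take $A=K^{1/4}$.

For $s\in I$ and $u\in J$ we have $T<u-s<3T$. For fixed $s$ these ranges are disjoint for different levels. The process $\E[q_s\mid\cF_u]$ is a bounded martingale in $u$, and $m_s^u$ is a bounded reverse martingale. By Doob's inequality and orthogonality, their oscillations over these ranges have mean squares whose sum over levels is at most $C$. Hence, with $u_0=\min J$,
\[
\E\max_{u\in J}|P_u-P_{u_0}|\leq CK^{-1/2}.
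\]
Finally,
\[
\E P_{u_0}=\E\frac1T\sum_{s\in I}\fa(s,u_0)\geq\E\frac1T\sum_{s\in I}\fa_s .
\]
By Lemma~\ref{l:haar}, the last expression differs from $N_*^{-1}\sum_s\E\fa_s$ by at most $CK^{-1/2}$. So this average is $O(K^{-1/4})$.
\end{proof}

\section{Polynomial growth of the gaps}\label{s:growth}

We prove Proposition~\ref{p:growth}. The parameters $\theta\in(0,1)$, $K\geq2$ and $\alpha\in(0,0.01)$ will be fixed at the end. Constants $C$ do not depend on them. Terms $o(1)$ tend to zero as $N\to\infty$ with these parameters fixed.

\paragraph{Step 1: Choice of scales.}
Choose $n_0$ uniformly among the multiples of $2K$ with $16^{n_0}\geq N^{0.82}$ and $n_1:=n_0+2K\leq n_*$. For large $N$ there are at least $cK^{-1}\log N$ of them. Choose $n$ uniformly in $\{n_0+1,\dots,n_0+K\}$, and $W$ uniformly at level $n$. Then $T\geq N^{0.82}$, and Lemma~\ref{l:tight} applies with a constant independent of $K$. Let $\Lambda$ and $\Lambda^*$ be the intervals of levels $n_0+K$ and $n_1$ containing $W$.

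Write $\hat x=\min\{x,N^\alpha\}$. Call $s\in W$ \emph{regular} if the following hold:
\begin{enumerate}[label=(R\arabic*)]
\item $\hat\Gamma_{n_1}(s)\leq2\hat\Gamma_{n_0}(s)$;
\item both level-$(n_0+K)$ neighbours $\Lambda'$ of $\Lambda$ lie in $\Lambda^*$ and satisfy $\hat Y(\Lambda^*)\leq2\hat Y(\Lambda')$.
\end{enumerate}
Let $\varrho$ be the fraction of steps of $W$ that are not regular. For fixed $s$, the sequence $\log\hat\Gamma_k(s)$ is nondecreasing in $k$ and lies in $[0,\alpha\log N]$. So its mean increment from $n_0$ to $n_1$ is at most $CK\alpha$. The same holds for $\log\hat Y$ along the nested intervals containing $s$. Markov's inequality gives
\begin{equation}\label{eq:irr}
\E\varrho\leq CK\alpha+2\cdot16^{-K}.
\end{equation}

We claim that
\begin{equation}\label{eq:reg}
\Gamma_{n_0}(s)\geq\hat Y(\Lambda)/4\qquad\text{for every regular }s.
\end{equation}
We may assume $\Gamma_{n_0}(s)<N^\alpha/4$. Then (R1) gives $\Gamma_{n_1}(s)\leq2\Gamma_{n_0}(s)$. Let $B=B_k^\pm(s)$ attain the minimum defining $\Gamma_{n_1}(s)$. If $k\leq n_0$, then $\Gamma_{n_1}(s)\geq2^{2K}\Gamma_{n_0}(s)$, which is impossible. Hence $Y(B)\geq\Gamma_k(s)\geq\Gamma_{n_0}(s)$, which forces $k\geq n_1-1$. So $B$ contains a neighbour $\Lambda'$ of $\Lambda$, and $Y(B)\leq2\Gamma_{n_0}(s)$. By (R2),
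\[
\hat Y(\Lambda)\leq\hat Y(\Lambda^*)\leq2Y(\Lambda')\leq4\Gamma_{n_0}(s).
\]

\paragraph{Step 2: The gap has a well-defined size.}
From now on $G=G(\Lambda)$, $Y=1+G$ and $\kappa=e^{-G}$. Define the $\eta$-measurable quantity
\[
g=\inf\big\{x\geq2:\ \E[e^{3G/x}\mid\eta]\leq2\big\}.
\]

\begin{lemma}\label{l:size}
For every $\theta>0$, $\P(Y\leq\theta g\mid\eta)\leq C\theta$.
\end{lemma}

\begin{proof}
Put $k(x)=\E[(1+(e^x-1)\kappa)^{-1/2}\mid\eta]$. By Lemma~\ref{l:ibp}, $k(x)$ is a constant multiple of
\[
\int\exp\Big(-\frac{|\omega|^2}{2\sigma^2}+\sum_s\omega_s\Big)\big(Z_N^2(1-\kappa)+e^xZ_N^2\kappa\big)^{-1/2}\,d\omega .
\]
Both $Z_N^2(1-\kappa)$ and $Z_N^2\kappa$ are mixtures of exponentials of affine functions of $\omega$. So the integrand is log-concave in $(\omega,x)$. Marginals of log-concave functions are log-concave \cite{Pr}, so $k$ is log-concave. Also $k(0)=1$.

Let $\ell=\theta g$ and $p=\P(Y\leq\ell\mid\eta)$. We may assume $p>0$, so that $\ell\geq1$. If $Y\leq\ell$, then $(e^\ell-1)\kappa\geq e-1$. Hence $k(\ell)\leq1-p/3$. If $G\geq x$, then $(e^x-1)\kappa\leq1$. Therefore, for $x\geq\ell$,
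\[
\P(G\geq x\mid\eta)\leq\sqrt2\,k(x)\leq\sqrt2\,k(\ell)^{x/\ell}\leq\sqrt2\,e^{-px/(3\ell)}.
\]
This tail bound gives $g\leq C\ell/p$, that is, $p\leq C\theta$.
\end{proof}

\paragraph{Step 3: A vector field with small divergence.}
Let $\gamma=\theta g/8$, $w_s=w_s^{\gamma,n}$ and $\cS=\{s\in W:\Gamma_n(s)>\gamma\}$. Let $\bar\psi(q)=\psi(16q-13)$, which vanishes for $q\leq7/8$ and equals $1$ for $q\geq15/16$. Define
\[
y_s=\bar\psi(q_s)\,w_s,\qquad\Psi=\1\{g\leq N^\alpha\}\,\psi\big(Y/(\theta g)\big),\qquad V_s=g\,\Psi\,h_s\,y_s .
\]
The field $V$ and its gradient vanish outside the event $\mathcal E=\{g\leq N^\alpha,\ Y>\theta g\}$. On $\mathcal E$, \eqref{eq:reg} gives $\Gamma_n(s)\geq2\gamma$ for every regular $s$. For such $s$ we therefore have $w_s=1$ and $\nabla w_s=0$.

Put $\cV=T^{-2}\sum_{s\in\cS,\,t\in W}|C_{st}|\leq256$. Since $T\gg\sqrt N$, \eqref{eq:a1} and Proposition~\ref{p:rs} give $\E\cV=o(1)$. On $\Omega_N$, Proposition~\ref{p:cut} gives $\cV\leq C(\theta g)^{-4}$. Hence
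\begin{equation}\label{eq:V}
g^2\cV\leq C\theta^{-2}\cV^{1/2},\qquad g\cV^{1/3}\leq C\theta^{-1}\cV^{1/12}\qquad\text{on }\Omega_N .
\end{equation}

\begin{lemma}\label{l:div}
$\E\,\delta(V)^2\leq C\theta^{-2}\big(K^{-1}+(\E\varrho)^{1/2}\big)+o(1)$.
\end{lemma}

\begin{proof}
We use \eqref{eq:ibp2}. Its integrand vanishes outside $\mathcal E$ and is bounded by a power of $N$. So we may work on $\mathcal E\cap\Omega_N$. The first term is at most $CN^{2\alpha}/T=o(1)$. The second is at most $g^2\cV$, whose mean is $o(1)$ by \eqref{eq:V}.

The third term is the trace of the square of the matrix $(\partial_tV_s)=A^1+A^2+A^3$, where
\begin{gather*}
A^1_{st}=\theta^{-1}\psi'\big(Y/(\theta g)\big)\,h_sy_s\,\partial_tG,\\
A^2_{st}=g\Psi h_s\bar\psi'(q_s)\,w_s\,C_{st},\qquad A^3_{st}=g\Psi h_s\bar\psi(q_s)\,\partial_tw_s .
\end{gather*}
Rows with $s\notin\cS$ vanish, so we may restrict both indices to $\cS$. With this restriction, the Hilbert--Schmidt norms satisfy
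\[
\|A^1\|\leq C\theta^{-1},\qquad\|A^2\|^2\leq Cg^2\cV,\qquad\|A^3\|^2\leq Cg^2\gamma^{-2}\varrho\leq C\theta^{-2}\varrho .
\]
The last bound is Proposition~\ref{p:cut}, since only irregular rows of $A^3$ are nonzero. By Cauchy--Schwarz, all terms of the trace other than $\operatorname{tr}(A^1A^1)$ have total mean at most $C\theta^{-2}(\E\varrho)^{1/2}+o(1)$.

The matrix $A^1$ has rank one, so
\[
\operatorname{tr}(A^1A^1)\leq C\theta^{-2}\Big(\sum_sh_sy_s\,\partial_sG\Big)^2\leq C\theta^{-2}\Big[\Big(\sum_sh_s\bar\psi(q_s)\,\partial_sG\Big)^2+\varrho^2\Big].
\]
Given $n_0$ and $\Lambda$, the function $b_s=\bar\psi(q_s)\partial_sG$ does not depend on $(n,W)$. Lemma~\ref{l:haar} completes the proof.
\end{proof}

\paragraph{Step 4: The response of the statistic.}
Modify the statistic by setting
\[
\tilde M_u=M_u\,\E[e^{G/g}\mid\cF_u],\qquad\tilde D=\log\sum_{u\in J}\tilde M_u-\log\sum_{u\in J'}M_u .
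\]
We have $0\leq\tilde D-D\leq\log\max_u\E[e^{G/g}\mid\cF_u]$. By Doob's inequality, the definition of $g$ and Lemma~\ref{l:tight},
\begin{equation}\label{eq:Dt}
\E|\tilde D|\leq C .
\end{equation}

\begin{lemma}\label{l:resp}
There is a random variable $\mathrm{Err}\geq0$ with $\E[\mathrm{Err}]=o(1)$ such that
\[
V\cdot\nabla\tilde D\geq\frac{\Psi}{4T}\sum_{s\in I}y_s-\mathrm{Err}.
\]
\end{lemma}

\begin{proof}
The statistic $\tilde D$ does not depend on $\omega_s$ for $s\in I'$, and its second term does not depend on $\omega_s$ for $s\in I$. So $V\cdot\nabla\tilde D$ is a convex combination, over $u\in J$, of the quantities $g\Psi T^{-1}\sum_{s\in I}y_s\partial_s\log\tilde M_u$. These are bounded by $CN^\alpha$, so we may assume $\xi\in\Omega_N$.

Fix $u\in J$. Let $\xi'$ be obtained from $\xi$ by resampling $\omega_{>u}$ from its conditional law given $\cF_u$, tilted by $e^{G/g}$. Denote by $\tilde\E_u$ the expectation over this resampling, and mark quantities computed in $\xi'$ by a prime. The weights $y_s$ keep their original values. By \eqref{eq:Mu},
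\[
\partial_s\log\tilde M_u=\tilde\E_u\big[q_s^u-q'_s+g^{-1}\partial_sG'\big].
\]

Let $\la\cdot\ra_\lambda$ be the law of two replicas tilted by $e^{-\lambda O_\Lambda}$. Then
\[
\partial_sG=2q_s-\la r_s(X')+r_s(X'')\ra_\lambda ,\qquad\lambda\la O_\Lambda\ra_\lambda\leq\log\la e^{\lambda O_\Lambda}\ra_\lambda=G .
\]
Applying these relations in $\xi'$, together with \eqref{eq:excl}, gives
\[
\sum_{s\in I}y_s\,\partial_sG'\geq\sum_{s\in I}y_s\big(2q'_s-\tfrac32\big)-G'/\lambda .
\]
Consequently $\sum_{s\in I}y_s\partial_s\log\tilde M_u$ is at least
\[
\frac1g\sum_{s\in I}y_s\big(2q_s-\tfrac32\big)-\sum_{s\in I}y_s|q_s^u-q_s|-\Big(1-\frac2g\Big)\tilde\E_u\sum_{s\in I}y_s(q'_s-q_s)-\frac{\tilde\E_u[G']}{g\lambda}.
\]
The first term is at least $(4g)^{-1}\sum_sy_s$, since $q_s\geq7/8$ when $y_s>0$. It remains to show that each of the three other terms, multiplied by $g\Psi/T$ and maximized over $u\in J$, is bounded by a variable of mean $o(1)$.

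\emph{Second term.} If $y_s>0$, then $Y(B^+_{n-1}(s))>\gamma/2$. By \eqref{eq:a2}, the quantity $\fa:=\fa(s,s+T)$ is at most $Ce^{-\theta g/16}$. Equivalently, $g\leq16\theta^{-1}\log(C/\fa)$. Now $\fa$ depends only on $\xi$, we have $\fa\leq\fa_s$, and $u>s+T$ for all $u\in J$. By \eqref{eq:a1},
\[
\E\Big[g\,y_s\max_{u\in J}|q_s^u-q_s|\,;\Omega_N\Big]\leq C\theta^{-1}\E\big[\fa^{1/2}\log(C/\fa)\big]\leq C\theta^{-1}\E\,\fa_s^{1/4}.
\]
The average over $s\in I$ and over the window is $o(1)$ by Proposition~\ref{p:rs}.

\emph{Third term.} Recall that $g\geq2$. When $\xi'\in\Omega_N$, Lemma~\ref{l:comp} bounds the contribution by $CN^\alpha/(\lambda T)+Cg\cV^{1/3}$. Its mean is $o(1)$, by \eqref{eq:V} and because $\lambda T\geq N^{0.02}$. The event $\xi'\notin\Omega_N$ contributes at most
\[
N^\alpha\max_u\E\big[e^{G/g}\1_{\Omega_N^c}\bigm|\cF_u\big].
\]
Its mean is $o(1)$ by Doob's $L^2$ inequality, H\"older's inequality and \eqref{eq:Omega}.

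\emph{Fourth term.} It contributes at most
\[
\frac{N^\alpha}{\lambda T}\max_u\E\big[(G/g)\,e^{G/g}\bigm|\cF_u\big].
\]
The maximum has bounded mean by Doob's $L^2$ inequality and the definition of $g$.
\end{proof}

\paragraph{Step 5.}
\begin{proof}[Proof of Proposition~\ref{p:growth}]
Apply \eqref{eq:ibp} to $F=\arctan\tilde D$. By Lemma~\ref{l:resp},
\[
\E\Big[\frac{\Psi}{1+\tilde D^2}\cdot\frac1T\sum_{s\in I}y_s\Big]\leq8\big(\E\,\delta(V)^2\big)^{1/2}+o(1).
\]
Splitting according to whether $|\tilde D|\leq A$, and using \eqref{eq:Dt}, we get for $A\geq1$
\[
\E\Big[\frac\Psi T\sum_{s\in I}y_s\Big]\leq\frac CA+16A^2\big(\E\,\delta(V)^2\big)^{1/2}+o(1).
\]

We now remove the cutoffs from the left-hand side. Replacing $w_s$ by $1$ costs at most $C\E\varrho$. Replacing $\Psi$ by $\1\{g\leq N^\alpha\}$ costs at most $C\theta$, by Lemma~\ref{l:size}. Replacing the average over $I$ by the average over $W$ costs at most $CK^{-1/2}$, by Lemma~\ref{l:haar}. Thus, for $s$ uniform in $W$,
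\begin{equation}\label{eq:final}
\P\big(q_s\geq\tfrac{15}{16},\ g\leq N^\alpha\big)\leq C\Big(\frac1A+\theta+K^{-1/2}+\E\varrho\Big)+16A^2\big(\E\,\delta(V)^2\big)^{1/2}+o(1).
\end{equation}

On the other hand, suppose that $g>N^\alpha$, that $Y>\theta g$, and that $s$ is regular. Then \eqref{eq:reg} gives
\[
\Gamma_{n_*}(s)\geq\Gamma_{n_0}(s)\geq\theta N^\alpha/4\geq N^{\alpha/2}.
\]
Hence $\P(q_s\geq\frac{15}{16},\ \Gamma_{n_*}(s)<N^{\alpha/2})$ is also bounded by the right-hand side of \eqref{eq:final}, with a larger $C$.

Choose first $A$ large and $\theta$ small, then $K$ large, then $\alpha$ small. By Lemma~\ref{l:div} and \eqref{eq:irr}, this bound is at most $\delta_0/2$ for large $N$. The step $s$ is uniform in $\{1,\dots,N_*\}$, and $N_*/\bN\to1$. The proposition follows with $\alpha/2$ in place of $\alpha$.
\end{proof}

\section{Localized steps have positive density}\label{s:loc}

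We prove Proposition~\ref{p:loc}. This is the only place where $\ff=\ff(\beta)<0$ is used.

\paragraph{Step 1: The mean overlap is positive.}
Let $\iota$ be the indicator of the union of the middle thirds of the steps. For $x\geq0$, let $Z^{(x)}$ be the partition function, normalized to have mean one, with Hamiltonian $\beta\int_0^N(1+x\iota)\,\xi_1(X_\tau,\tau)\,d\tau$. Put
\[
N_x=\int_0^N(1+x\iota)^2d\tau=N+(2x+x^2)\bN/3 .
\]
After a time change, $Z^{(x)}$ is a partition function of length $N_x$ with constant coupling $\beta$, for a Brownian path whose variance rate is at most $1$. Adding an independent Gaussian path restores the rate $1$. Translating the noise along this extra path preserves its law. So $Z_{N_x}$ is an average of variables distributed as $Z^{(x)}$. Jensen's inequality and \eqref{eq:f} give
\[
\E\log Z^{(x)}\leq\E\log Z_{N_x}\leq\ff N_x .
\]
The function $x\mapsto\E\log Z^{(x)}+\beta^2R(0)N_x/2$ is convex. By \eqref{eq:omega}, its derivative at $0$ is $\sum_s\E\omega_s=\sigma^2\sum_s(1-\E q_s)$. Compare this derivative with a difference quotient, and use $\E\log Z_N=\ff N+o(N)$. For fixed $x>0$ we obtain
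\[
\sigma^2\Big(1-\frac1{\bN}\sum_s\E q_s\Big)\leq(2+x)\Big(\frac\ff3+\frac{\sigma^2}2\Big)+o(1).
\]
Taking $x$ small shows that $\bN^{-1}\sum_s\E q_s\geq c_1:=|\ff|/(3\sigma^2)$ for large $N$.

\paragraph{Step 2: Overlaps close to one occur.}
Consider the increment path $(X_{s-1+\tau}-X_{s-1})_{0\leq\tau\leq1}$ of a uniformly chosen step. Under $\mathbf P_0$ the increment paths of different steps are independent. By \eqref{eq:entropy}, superadditivity and convexity, its law under $\P$ has relative entropy at most $C$ with respect to Wiener measure. Hence there is a compact set $\mathcal K\subset C([0,1];\R^d)$, independent of $N$, which contains it with probability at least $1-c_1/4$.

Partition the paths on step $s$ with increments in $\mathcal K$ into cells. Each cell is specified by a small cube containing the starting point and by an element of a fine finite partition of $\mathcal K$. We can arrange that $o_s\geq31/32$ for any two paths in the same cell. Each cell has nonzero overlap with at most $C$ cells. If $p_i$ are the polymer probabilities of the cells, then
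\[
\la o_s\,;\text{ both increment paths in }\mathcal K\ra\leq C\sum_ip_i^2\leq C\la\1\{o_s\geq\tfrac{31}{32}\}\ra .
\]
By Step 1, $\bN^{-1}\sum_s\E\la\1\{r_s\geq\frac{31}{32}\}\ra\geq c_2$ for some $c_2>0$.

\paragraph{Step 3.}
By Step 2 and \eqref{eq:omega}, for a suitable constant $C_1$ the events
\[
E_s=\big\{\la\1\{r_s\geq\tfrac{31}{32}\}\ra\geq c_2/2,\ |\omega_s|\leq C_1\big\}
\]
have average probability at least $c_2/4$. Start from a configuration in $E_s$ and increase $\omega_s$ by $\ell$. Replicas are reweighted by $e^{\ell r_s}$, so those with $r_s\leq61/64$ now have probability at most $2e^{-\ell/64}/c_2$. For a large constant $\ell$, the new configuration has $q_s\geq15/16$. Under this shift $Z_N$ grows by a factor at most $e^\ell$. So the density $e^{-U}$ is multiplied by at least $\exp(-(\ell C_1+\ell^2/2)/\sigma^2)$. Therefore $\P(q_s\geq15/16)\geq c\,\P(E_s)$, which proves Proposition~\ref{p:loc}. The proof of Theorem~\ref{t:main} is complete. \qed

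\appendix
\section{Local bounds on the noise}\label{s:app}

\paragraph{Entropy.}
The relative entropy of the polymer measure with respect to $\mathbf P_0$ is $\la\cH\ra-\beta^2R(0)N/2-\log Z_N$. Gaussian integration by parts gives $\E\la\cH\ra\leq\beta^2R(0)N$, and Jensen's inequality gives $\E\log Z_N\geq-\beta^2R(0)N/2$. Also $\mathbf E_0\exp(\max_\tau|X_\tau|^2/(4N))\leq C$. Convexity of relative entropy and the entropy inequality yield
\begin{equation}\label{eq:entropy}
\mathrm{Ent}(\text{law of }X\mid\mathbf P_0)\leq CN,\qquad\E\max_{\tau\leq N}|X_\tau|^2\leq CN^2 .
\end{equation}

\paragraph{Unit-time kernels.}
Let $p$ be the heat kernel at time $1$, and let $\mathbf E_{x,y}$ be the expectation for the Brownian bridge from $x$ to $y$ on $[s-1,s]$. For $1\leq s\leq\bN+1$, put $\cH_s=\beta\int_{s-1}^s\xi_1(X_\tau,\tau)d\tau-\beta^2R(0)/2$ and
\begin{equation}\label{eq:K}
K_s(x,y)=p(y-x)\,\mathbf E_{x,y}[e^{\cH_s}],\qquad A_s(x,y)=\max\big\{\mathbf E_{x,y}[e^{2\cH_s}],\ 1/\mathbf E_{x,y}[e^{\cH_s}]\big\}.
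\end{equation}
Then $A_s^{-1}\leq K_s/p\leq A_s$.

Write the bridge as a linear function plus a bridge $b$ from $0$ to $0$. For fixed $b$, $\cH_s$ is a smooth Gaussian field in $(x,y)$. Each of its derivatives has variance bounded uniformly in $b$, $x$ and $y$. By Sobolev embedding, the supremum of $|\cH_s|$ over a unit cube has all exponential moments, uniformly in $b$ and in the cube. By Jensen's inequality, the supremum of $A_s$ over a unit cube has uniformly bounded moments of every order. Summing high moments over $s$ and over cubes shows that
\[
\mathcal A=\sup_{s,x,y}\frac{A_s(x,y)}{(N+|x|+|y|)^{0.0001}}
\]
has moments of every order bounded uniformly in $N$.

\paragraph{The event $\Omega_N$.}
Define
\[
\Omega_N=\big\{\mathcal A\leq N^{0.0001}\big\}\cap\Big\{\la\1\{\max_{\tau\leq N}|X'_\tau|>N^2\}\ra\leq e^{-N^2}\Big\}.
\]
The contribution to $Z_N$ of paths leaving the ball of radius $N^2$ has mean at most $Ce^{-cN^3}$. Moreover $\log Z_N\geq\mathbf E_0[\cH]-CN$, where $\mathbf E_0[\cH]$ is a centred Gaussian variable of variance at most $CN$. Together with the moment bounds on $\mathcal A$, this proves \eqref{eq:Omega}. On $\Omega_N$,
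\begin{equation}\label{eq:harnack}
A_s(x,y)\leq N^{0.001}\qquad\text{whenever }|x|,|y|\leq N^2 .
\end{equation}

\paragraph{Densities.}
Given $X_{u-1}=x$ and $X_{u+1}=z$, the density of $X_u$ is proportional to $K_u(x,\cdot)K_{u+1}(\cdot,z)$. Comparing it with the Gaussian density proportional to $p(\cdot-x)p(z-\cdot)$ bounds it by $C\mathcal A^4(N+|x|+|z|)$. By Cauchy--Schwarz and \eqref{eq:entropy},
\begin{equation}\label{eq:density}
\E\sup_y\rho_u(y)\leq CN .
\end{equation}

\end{document}
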